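# Homeomorphic but not diffeomorphic Milnor fibres of cusp singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that two smoothings of one normal surface singularity can have Milnor fibres that are homeomorphic but not diffeomorphic. For every $m\ge1$ we give a cusp singularity with $2^m$ such fibres, all simply connected and with second Betti number $2m+2$. Each fibre is the complement of an anticanonical cycle in a rational surface. Its homeomorphism type depends only on the cycle, while its smooth structure remembers a toric model of the surface up to mutation. The mutation classes are separated by subgroups of the modular group.

## Introduction

A *smoothing* of a normal surface singularity $(X,0)$ is a flat one-parameter deformation with smooth general fibre. The part of this fibre inside a small ball is the *Milnor fibre*. It is a compact oriented 4-manifold whose boundary is the link of $X$.

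A complete intersection has only one Milnor fibre, but a general singularity may have one for each smoothing component of its deformation space. For Gorenstein singularities, all these fibres have the same Betti numbers and signature. Looijenga and Wahl [20] introduced finer homological invariants to tell them apart. For cyclic quotient singularities, the Milnor fibres were classified up to diffeomorphism by Némethi and Popescu-Pampu [21], following Lisca's work on symplectic fillings [18].

Milnor fibres are special Stein fillings of the link. Homeomorphic but not diffeomorphic Stein fillings of one contact manifold were found by Akhmedov, Etnyre, Mark and Smith [1], and Akhmedov and Ozbagci [2] found such fillings of singularity links. A Stein filling, however, need not come from a smoothing; see [4]. To our knowledge, no singularity was known to have two homeomorphic but not diffeomorphic Milnor fibres.

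We construct such singularities among the *cusps*, whose minimal resolutions have a cycle of rational curves as exceptional divisor.

**Theorem.** *For every $m\ge1$, there is a cusp singularity $X_m$ with $2^m$ smoothings whose Milnor fibres*

(a) *are simply connected and have $b_2=2m+2$;*

(b) *are pairwise homeomorphic, by homeomorphisms equal to the identity on the link;*

(c) *are pairwise not diffeomorphic.*

For example, $X_1$ is resolved by a cycle of eleven curves with self-intersections
$$-2,\,-2,\,-2,\,-5,\,-4,\,-4,\,-2,\,-2,\,-5,\,-8,\,-4.$$

The closest earlier results concern rational surfaces with an anticanonical cycle. Looijenga [19] showed that smoothings of cusps produce such surfaces. The converse existence statement is due to Gross, Hacking and Keel [12] and to Engel [8]. Engel and Friedman [9] showed that every deformation type with negative definite cycle arises from a smoothing. Friedman [10, 11] proved that diffeomorphisms preserving the classes of the cycle preserve the generic ample cone, while lattice isometries need not do so. We add explicit families of surfaces that have the same cycle and the same lattice, together with an invariant that separates them.

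Sec. 1 collects the facts we use. In Sec. 2, we deduce the homeomorphisms from theorems of Nikulin and Boyer. In Sec. 3, we show that a diffeomorphism of Milnor fibres forces two explicit subgroups of $\mathrm{PSL}_2(\mathbb Z)$ to be conjugate. Sec. 4 solves the conjugacy problem for a class of such subgroups. The singularities $X_m$ are constructed in Sec. 5.

## 1. Preliminaries

**1.1. Notation.** We work over $\mathbb C$ and put $N=\mathbb Z^2$. A *pair* $(Y,D)$ is a smooth projective rational surface with an anticanonical cycle $D=D_1+\dots+D_n$ of smooth rational curves, $n\ge3$. Its *type* is the cyclic sequence of the numbers $d_i=-D_i^2$.

We call a pair *negative* if all $d_i\ge2$ and some $d_i\ge3$. The matrix $(D_i\cdot D_j)$ is then negative definite. We call a pair *generic* if no smooth rational $(-2)$-curve is disjoint from $D$. By adjunction, an irreducible curve of negative square on a generic pair is a component of $D$ or a $(-1)$-curve.

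**1.2. Cusps** (see [15]). Let $(Y,D)$ be negative, and extend the sequence $d_i$ periodically. Define vectors $w_i\in N$, $i\in\mathbb Z$, starting from a basis $w_0,w_1$, by
$$w_{i-1}+w_{i+1}=d_iw_i.$$
Let $A\in \mathrm{SL}_2(\mathbb Z)$ be given by $Aw_i=w_{i+n}$. Then $\operatorname{tr}A>2$, and the $w_i$ are the lattice points on the boundary of the convex hull of $C\cap N$, where $C$ is an open quadrant bounded by the eigenlines of $A$. Let $q$ be the product of two eigencoordinates that are positive on $C$.

Write the points of the torus $N\otimes\mathbb C^*$ as $(\theta,y)\in (N_{\mathbb R}/N)\times N_{\mathbb R}$. In the toric surface with rays $w_i$, take the union of all toric curves and the set $\{y\in C,\ q(y)\ge c\}$. Its quotient by $\langle A\rangle$ is a compact 4-manifold $W$. The boundary $L$ of $W$ is a torus bundle over the circle with monodromy $A$.

Cusps are taut [16], so for large $c$ we may identify $W$ with a neighbourhood of $D$. We write
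$$Y=U\cup_L W,\qquad U=U(Y).$$
We have $H_2(L)=\mathbb Z$ and $H_1(L)=\mathbb Z\oplus G$, where the finite group
$$G=\operatorname{coker}(A-1)$$
has at most two generators.

An adjacent quadrant defines the *dual cusp*. Its cycle is obtained from the type of $D$ by replacing each maximal string $(a+3,2^b)$ by $(2^a,b+3)$. Here $a,b\ge0$, and exponents denote repetition.

**1.3. Smoothings.** We use the following result of Engel and Friedman [9, §5], combined with Looijenga's description of the Milnor fibre [19, Ch. III].

**Theorem.** *For every negative pair $(Y,D)$, the cusp dual to $D$ has a smoothing whose Milnor fibre is orientation-preservingly diffeomorphic to $U(Y)$.*

More precisely, both cusps lie on one singular Inoue surface, which is topologically the suspension of $L$. Smoothing the dual cusp and resolving the other gives a pair whose manifold $U$ is the Milnor fibre. By [9], the smoothing can be chosen so that this pair is deformation equivalent to $(Y,D)$.

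**1.4. Seeds.** A *seed* is a finite list $s=(v_1,\dots,v_Q)$ of primitive vectors in $N$. Choose a smooth projective toric surface $\bar Y$ whose fan contains their rays. For each $k$, choose a point $p_k$ in the open orbit of the boundary curve corresponding to $v_k$, with all $p_k$ distinct. Let $\pi\colon Y\to\bar Y$ be the blow-up of these points, let $E_k$ be the exceptional curves, and let $D$ be the strict transform of the boundary. We say that $(Y,D)$ is *built from* $s$.

A *toric model* of a pair is such a presentation of it, possibly after blowing up nodes of $D$. Its seed is defined up to $\mathrm{GL}_2(\mathbb Z)$.

**1.5. Lemma.** *Let $(Y,D)$ be a negative pair built from $(v_1,\dots,v_Q)$.*

(a) *If the points $p_k$ are very general, the pair is generic.*

(b) *If the $v_k$ generate $N$, then $U$ is simply connected.*

(c) *The intersection form on $H_2(U)$ has radical $\mathbb Z$, and the quotient lattice $\Lambda$ has signature $(1,Q-3)$.*

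*Proof.* (a) Consider a nonzero class $\pi^*\lambda-\sum a_kE_k$ orthogonal to all $D_i$. Some $a_k$ is nonzero, because the boundary curves generate $\operatorname{Pic}\bar Y$. The restriction of this class to $D$ lies in $\operatorname{Pic}^0D\cong\mathbb C^*$. As a function of $p_k\in\mathbb C^*$, it is a constant multiple of $p_k^{\pm a_k}$. For very general points, therefore, no such class restricts trivially, and no curve is disjoint from $D$.

(b) The manifold $U$ is a deformation retract of $Y\setminus D$. The latter is the union of the torus and the curves $E_k\setminus D$. A small loop around $E_k$ has class $v_k$ in the fundamental group $N$ of the torus. Hence $\pi_1(U)=N/\langle v_1,\dots,v_Q\rangle$.

(c) There is an exact sequence
$$0\to H^1(D)\to H_2(U)\to H_2(Y)\to H^2(D).$$
Thus $H_2(U)$ is an extension of the orthogonal complement of the $D_i$ by $\mathbb Z$. It remains to use $b_2(Y)=n-2+Q$, the negative definiteness of $D$, and the Hodge index theorem. ∎

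**1.6. Mutations.** For a primitive vector $v$, put
$$T_v(w)=w+\det(v,w)\,v.$$
Then $T_{-v}=T_v$, and $gT_vg^{-1}=T_{gv}^{\det g}$ for $g\in\mathrm{GL}_2(\mathbb Z)$.

The *mutation* of a seed at $v_k$ replaces $v_k$ by $-v_k$, replaces $v_j$ by $T_{v_k}(v_j)$ when $\det(v_k,v_j)>0$, and keeps the other vectors. Up to $\mathrm{GL}_2(\mathbb Z)$, this is the effect on a toric model of the elementary transformation at $p_k$ in the ruling defined by $N\to N/\mathbb Zv_k$.

The next result is due to Hacking and Keating [13, Proposition 3.27]. It refines a theorem of Blanc [5].

**Theorem.** *Any two toric models of a generic pair are connected by elementary transformations and by toric blow-ups and their inverses. In particular, their seeds are related by mutations, up to order and the action of $\mathrm{GL}_2(\mathbb Z)$.*

Let $\Gamma(s)\subset\mathrm{PSL}_2(\mathbb Z)$ be the group generated by the $T_v$, $v\in s$. A mutation keeps one generator and conjugates some of the others by it, so it does not change $\Gamma(s)$.

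**Corollary.** *If $s$ and $s'$ are the seeds of two toric models of one generic pair, then $\Gamma(s)$ and $\Gamma(s')$ are conjugate in $\mathrm{PGL}_2(\mathbb Z)$.*

## 2. The homeomorphism type

**2.1.** We need two classification results.

The first is due to Nikulin [22, Corollary 1.9.4 and Theorem 1.14.2]. Let $\Lambda,\Lambda'$ be even indefinite lattices of the same signature. Suppose that $\Lambda^*/\Lambda$ has at most $\operatorname{rk}\Lambda-2$ generators. Then every isomorphism of their discriminant quadratic forms is induced by an isometry $\Lambda\to\Lambda'$.

The second is due to Boyer [6, Theorem 0.7 and Proposition 0.8]. Let $M,M'$ be compact simply connected smooth oriented 4-manifolds with the same connected boundary $\Sigma$. Each has an exact sequence
$$0\to H_2(\Sigma)\to H_2(M)\to H_2(M)^*\xrightarrow{\ \partial\ }H_1(\Sigma)\to0.\tag{1}$$
Suppose that an isometry $\Phi\colon H_2(M)\to H_2(M')$, together with $(\Phi^*)^{-1}$, identifies the two sequences and induces the identity on their outer terms. If $M\cup_\Sigma(-M')$ is spin, then the identity of $\Sigma$ extends to a homeomorphism $M\to M'$.

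**2.2. Proposition.** *Let $(Y,D)$ and $(Y',D')$ be negative pairs of the same type, each built from a seed of $Q\ge5$ vectors generating $N$. If $Q=5$, assume that $G$ is cyclic. Let $M,M'$ be the corresponding Milnor fibres of the dual cusp $X$. Then the identity of the link $\Sigma$ of $X$ extends to a homeomorphism $M\to M'$.*

*Proof.* The singularity $X$ is Gorenstein. A generator of the relative dualizing sheaf of a smoothing gives a nowhere zero holomorphic 2-form on the Milnor fibre, and hence a spin structure (cf. [20]). On $\Sigma$, this is the spin structure given by a generator of $\omega_{X,0}$. Two such generators differ by a unit, which is homotopic to a constant near $0$. Thus the spin structures of $M$ and $M'$ agree on $\Sigma$, and
$$Z=M\cup_\Sigma(-M')$$
is spin. In particular, the lattices $\Lambda,\Lambda'$ of Lemma 1.5 are even.

Let $F$ generate $H_2(\Sigma)$. The annihilator of $F$ in $H_2(M)^*$ is $\Lambda^*$. By (1), the map $\partial$ identifies $\Lambda^*/\Lambda$ with the torsion subgroup $G$ of $H_1(\Sigma)$, and likewise for $M'$.

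Suppose that $\xi\in\Lambda^*$ and $\xi'\in\Lambda'^*$ have the same image in $G$. The corresponding relative cycles glue to an integral class in $Z$ of square $\xi^2-\xi'^2$. This number is even, so the two discriminant quadratic forms on $G$ coincide. Both lattices have signature $(1,Q-3)$, and $G$ has at most $Q-4$ generators. By Nikulin's theorem, there is an isometry $\psi\colon\Lambda\to\Lambda'$ inducing the identity on $G$.

Choose $u\in H_2(M)^*$ with $u(F)=1$, and then $u'\in H_2(M')^*$ with $\partial u'=\partial u$. The number $u(F)$ is the intersection of $\partial u$ with $F$ in $\Sigma$, so $u'(F)=1$ too. The kernels of $u$ and $u'$ give splittings
$$H_2(M)=\mathbb ZF\oplus\Lambda,\qquad H_2(M')=\mathbb ZF\oplus\Lambda'.$$
The isometry $\Phi=\mathrm{id}\oplus\psi$ identifies the sequences (1) as required, and Boyer's theorem applies. ∎

## 3. Diffeomorphisms and toric models

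**3.1. Lemma.** *Every orientation-preserving diffeomorphism of $L$ is isotopic to the restriction of a diffeomorphism $g$ of $W$ such that*
$$g_*[D_i]=\eta\,[D_{\sigma(i)}]\quad\text{for all } i.$$
*Here $\sigma$ is a symmetry of the cycle, and the sign $\eta=\pm1$ does not depend on $i$.*

*Proof.* Let $B\in\mathrm{GL}_2(\mathbb Z)$ preserve $C$. In an eigenbasis of $A$, it is diagonal or antidiagonal with positive entries. Hence it preserves $q$, permutes the $w_i$, and satisfies $BAB^{-1}=A^{\pm1}$. Consider the maps
$$(\theta,y)\longmapsto(\eta B\theta+\theta_0,\ By),\qquad \eta=\pm1,\quad A\theta_0=\theta_0.\tag{2}$$
Each is a composition of a toric automorphism, a translation by the compact torus and, if $\eta=-1$, complex conjugation. These maps normalize $\langle A\rangle$. They therefore define diffeomorphisms of $W$, which act on the classes $[D_i]$ as stated.

The manifold $L$ is Haken. By Waldhausen's theorem [23], a diffeomorphism of $L$ is determined up to isotopy by the induced outer automorphism of
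$$\pi_1(L)=N\rtimes\langle A\rangle.$$
So it suffices to realize every orientation-preserving automorphism of this group by a map (2).

The subgroup $N$ is characteristic, being the kernel of the map to $H_1(L)/G$. An automorphism thus acts on $N$ by a matrix $B'$ and on the quotient $\mathbb Z$ by a sign $\delta$, where $B'AB'^{-1}=A^\delta$. It preserves orientation exactly when $\det B'=\delta$.

If $\delta=1$, then $B'$ is diagonal in the eigenbasis. If $\delta=-1$, it is antidiagonal. In both cases, the condition $\det B'=\delta$ says that its two nonzero entries have the same sign. Hence $B'=\eta B$ with $BC=C$.

After composing with a map (2), we may assume that the automorphism fixes $N$ pointwise and sends $A$ to $\nu A$ for some $\nu\in N$. This automorphism is induced by the translation with $\theta_0=(1-A)^{-1}\nu \bmod N$. ∎

**3.2. Exceptional spheres.** The following consequence of Seiberg–Witten theory is due to Li and Liu [17, Theorem A]. On a closed symplectic 4-manifold with $b^+=1$, let $e$ be the class of a smoothly embedded sphere with $e^2=K\cdot e=-1$. Then $e$ is the class of a symplectic sphere.

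On a pair $(Y,D)$, such a class is effective. Indeed, for an ample class $H$ we have $H\cdot e>0$. Then $H\cdot(K-e)<0$, and the Riemann–Roch theorem gives $h^0(e)\ge1$.

The next lemma is a case of Friedman's invariance of the generic ample cone [10, 11]. We include the argument.

**3.3. Lemma.** *Let $(Y,D)$ and $(Y',D')$ be generic negative pairs built from seeds. Let $f\colon Y\to Y'$ be an orientation-preserving diffeomorphism. Suppose that one of the isometries $\varphi=\pm f_*$ maps the classes of the components of $D$ bijectively to those of $D'$. Then $\varphi$ maps classes of $(-1)$-curves to classes of $(-1)$-curves.*

*Proof.* We have $\varphi(K_Y)=K_{Y'}$. Also, $\varphi$ maps classes of embedded spheres to classes of embedded spheres. By 3.2, the image of every $(-1)$-curve is effective.

Take an ample divisor on $\bar Y$ that is effective and supported on the boundary. Its pullback has positive square and is a nonnegative combination of the $D_i$ and the $E_k$. Its image under $\varphi$ is therefore effective and of positive square. Hence $\varphi$ maps the positive cone of $Y$ to that of $Y'$.

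The closed cone of curves of a generic pair is generated by the closed positive cone, the components of the cycle, and the $(-1)$-curves. So $\varphi$ maps the cone of curves of $Y$ into that of $Y'$. By symmetry, it maps it onto that cone.

A $(-1)$-curve $E$ spans an extremal ray, and hence so does $\varphi(E)$. An extremal ray of negative square is spanned by an irreducible curve $E'$. Since $\varphi(E)$ is primitive, $[E']=r\varphi(E)$ for an integer $r\ge1$. Adjunction gives $2p_a(E')-2=-r^2-r$. Thus $r=1$, and $E'$ is a $(-1)$-curve. ∎

**3.4. Proposition.** *Let $(Y,D)$ and $(Y',D')$ be generic negative pairs of the same type, built from seeds $s$ and $s'$ of $Q\ge5$ vectors. If $U(Y)$ and $U(Y')$ are diffeomorphic, then $\Gamma(s)$ and $\Gamma(s')$ are conjugate in $\mathrm{PGL}_2(\mathbb Z)$.*

*Proof.* Both manifolds have signature $4-Q\ne0$, so a diffeomorphism between them preserves orientation. The two surfaces are obtained from them by attaching the same manifold $W$. By Lemma 3.1, the diffeomorphism can be changed in a collar so that it extends to $f\colon Y\to Y'$. After a dihedral renumbering of $D'$, the isometry $\varphi=\eta f_*$ satisfies $\varphi[D_i]=[D_i']$.

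By Lemma 3.3, the classes $\varphi(E_k)$ are represented by $(-1)$-curves $E_k'$. These curves are disjoint, and
$$E_k'\cdot D_i'=E_k\cdot D_i.$$
Contracting them gives a pair of the same type as the toric pair on $\bar Y$. By Noether's formula, the complement of its cycle has Euler characteristic zero. Such a pair is toric [11, Lemma 2.7], and its type determines its fan up to $\mathrm{GL}_2(\mathbb Z)$.

Thus $(Y',D')$ has a toric model with seed $s$, besides the one with seed $s'$. Corollary 1.6 completes the proof. ∎

## 4. Reduced sets

**4.1.** Identify a primitive vector $\pm(x,y)$ with the point $x/y\in\mathbb P^1(\mathbb Q)$. The transformation $T_v$ depends only on this point, so $\Gamma(S)$ is defined for every finite set $S\subset\mathbb P^1(\mathbb Q)$.

A *Farey triangle* is a triple of points whose vectors have pairwise determinants $\pm1$. These triangles are the vertices of a trivalent tree $\mathcal T$, in which two triangles are adjacent if they share a side. The group $\mathrm{PGL}_2(\mathbb Z)$ acts on $\mathcal T$. The triangles containing a given point $v$ form a bi-infinite path, which $T_v$ translates by one step.

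**Definition.** A finite set $S\subset\mathbb P^1(\mathbb Q)$ of at least three points is *reduced* if each $v\in S$ has a Farey triangle $\Delta_v=\{v^-,v,v^+\}$ such that the open arcs $I_v$ with ends $v^\pm$ containing $v$ are pairwise disjoint.

We shall recover a reduced set from the quotient graph of its group. Degtyarev [7] used such graphs to distinguish Hurwitz orbits of factorizations in the modular group.

**4.2. Proposition.** *Let $S,S'$ be reduced sets. If $\Gamma(S)$ and $\Gamma(S')$ are conjugate in $\mathrm{PGL}_2(\mathbb Z)$, then $S'=gS$ for some $g\in\mathrm{PGL}_2(\mathbb Z)$.*

*Proof.* The image of a reduced set under $\mathrm{PGL}_2(\mathbb Z)$ is reduced. So we may assume that $\Gamma(S)=\Gamma(S')=\Gamma$.

For $w\ne v$ in $S$, the side $\{v^-,v^+\}$ separates $\Delta_w$ from $\Delta_v$. Hence $\Delta_v$ is a leaf of the subtree spanned by all the $\Delta_w$. The two edges at $\Delta_v$ outside this subtree lead to $T_v^{\pm1}\Delta_v$. Cut these edges at their midpoints, and let $H_v^\pm$ be the open half-trees containing $T_v^{\pm1}\Delta_v$.

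These $2|S|$ half-trees have pairwise disjoint closures. Moreover, $T_v$ maps the complement of $H_v^-$ onto the closure of $H_v^+$. By the ping-pong lemma, $\Gamma$ is free on the $T_v$, and the complement of all the $H_v^\pm$ is a fundamental domain.

Let $\mathcal F$ be this domain with its $2|S|$ half-edges removed. It is a subtree containing exactly one vertex from each $\Gamma$-orbit. The quotient $\Gamma\backslash\mathcal T$ is $\mathcal F$ with one loop attached at each $\Delta_v$.

Now delete from $\mathcal T$ every open edge whose two ends lie in the same $\Gamma$-orbit. The remaining components are exactly the translates of $\mathcal F$. This description involves only $\Gamma$. Hence the subtree $\mathcal F'$ constructed from $S'$ equals $\gamma\mathcal F$ for some $\gamma\in\Gamma$.

Finally, $\mathcal F$ determines $S$. Its leaves are the triangles $\Delta_v$, and $v$ is the point of $\Delta_v$ opposite to the side crossed by $\mathcal F$. Therefore $S'=\gamma S$. ∎

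## 5. Construction of the singularities

**5.1. Two blocks.** For an integer $j$ and a reduced fraction $x/y$ with $0<x/y<1$, consider the vector $(jy-x,y)$. It represents the point $j-x/y$. Each row of fractions in the table gives, in this way, a subdivision of the cone between $(j,1)$ and $(j-1,1)$ into unimodular cones.

| Block | Fractions $x/y$ | Marked fractions | Toric numbers $-\bar D_i^2$ |
|---|---|---|---|
| $0$ | $\frac16,\ \frac15,\ \frac14,\ \frac27,\ \frac13,\ \frac12$ | $\frac16,\ \frac27$ | $1,2,3,1,3,2$ |
| $1$ | $\frac16,\ \frac2{11},\ \frac15,\ \frac14,\ \frac13,\ \frac12$ | $\frac2{11},\ \frac13$ | $2,1,3,2,2,2$ |

The last column comes from the rule that the sum of the two neighbours of a ray generator is $-\bar D_i^2$ times that generator. Blowing up one point on each marked curve turns both rows into the same sequence
$$\beta=(2,2,3,2,3,2).$$
The two blocks also have the same first ray and the same last ray. So the choice of block does not affect the self-intersections of the other boundary curves.

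*Remark.* This coincidence comes from the zero continued fractions $[1,2,3,1,2]$ and $[2,1,3,2,1]$. Such coincidences were studied by Hacking, Tevelev and Urzúa [14]. For $j=1$, the corresponding matrix identity is $T_{(5,6)}T_{(5,7)}=T_{(9,11)}T_{(2,3)}$, which is conjugate to an identity found by Auroux [3].

**5.2. The surfaces.** Fix $m\ge1$ and $\varepsilon=(\varepsilon_1,\dots,\varepsilon_m)\in\{0,1\}^m$. Take the complete fan with the following rays, in counterclockwise order:
$$\begin{gathered}(1,0),\ (m,1),\ (m-1,1),\ \dots,\ (0,1),\\ \underline{(-1,3)},\ (-1,2),\ (-1,1),\ \underline{(-2,1)},\ (-1,0),\ (0,-1),\ (1,-2),\ \underline{(2,-3)},\ (1,-1).\end{gathered}$$
For $j=1,\dots,m$, insert block $\varepsilon_j$ between $(j,1)$ and $(j-1,1)$. All cones of the resulting fan are unimodular.

Let $s_\varepsilon$ consist of the three underlined vectors and the $2m$ marked vectors of the blocks. Thus $Q=2m+3$. Let $(Y_\varepsilon,D_\varepsilon)$ be the pair built from $s_\varepsilon$ on this fan, with very general points. In the same order, its type is
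$$(\,m+1,\ 6,\ \beta,\ 8,\ \beta,\ \dots,\ 8,\ \beta,\ 5,\ 2,2,3,2,2,2,2,2,3\,),\tag{3}$$
where $\beta$ occurs $m$ times and $8$ stands between consecutive copies.

This type does not depend on $\varepsilon$, and it shows that the pairs are negative. By Lemma 1.5, they are generic. Define $X_m$ to be the cusp dual to (3). For $m=1$, the rule in 1.2 gives the cycle stated in the Introduction.

**5.3. Lemma.** *For $m=1$, the group $G$ is cyclic.*

*Proof.* Up to conjugation, inversion and transposition, $A$ is the product of the matrices $\left(\begin{smallmatrix}d_i&-1\\1&0\end{smallmatrix}\right)$. These operations do not change the isomorphism class of $G$. For the sequence
$$(2,6,2,2,3,2,3,2,5,2,2,3,2,2,2,2,2,3),$$
the product is
$$\begin{pmatrix}82193&-38269\\45406&-21141\end{pmatrix}.$$
Its off-diagonal entries are coprime. Hence $G$ is cyclic, of order $\operatorname{tr}A-2=61050$. ∎

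**5.4. Proposition.** *For $\varepsilon\ne\varepsilon'$, the groups $\Gamma(s_\varepsilon)$ and $\Gamma(s_{\varepsilon'})$ are not conjugate in $\mathrm{PGL}_2(\mathbb Z)$.*

*Proof.* The marked vectors of block $1$ satisfy
$$T_{(3j-1,\,3)}(11j-2,\,11)=-(4j-3,\,4).$$
We may therefore replace the point $j-\frac2{11}$ by $j-\frac34$ without changing the group. This gives $\Gamma(s_\varepsilon)=\Gamma(S_\varepsilon)$, where $S_\varepsilon$ consists of the points in the following table.

| Present | Points $v$ | Arcs $I_v$ |
|---|---|---|
| always | $-2,\ \ -\frac23,\ \ -\frac13$ | $(-\infty,-1),\ \ (-1,-\frac12),\ \ (-\frac12,0)$ |
| if $\varepsilon_j=0$ | $j-\frac27,\ \ j-\frac16$ | $(j-\frac13,j-\frac14),\ \ (j-\frac15,j)$ |
| if $\varepsilon_j=1$ | $j-\frac34,\ \ j-\frac13$ | $(j-1,j-\frac23),\ \ (j-\frac12,j)$ |

Each point forms a Farey triangle with the ends of its arc, and the arcs are disjoint. So $S_\varepsilon$ is reduced. If the two groups are conjugate, Proposition 4.2 gives $g\in\mathrm{PGL}_2(\mathbb Z)$ with $gS_\varepsilon=S_{\varepsilon'}$.

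The map $g$ preserves the number $\rho(x/y,x'/y')=|xy'-x'y|$ attached to two reduced fractions. We have
$$\rho(-\tfrac13,-\tfrac23)=3,\qquad\rho(-\tfrac23,-2)=4,\qquad\rho(-\tfrac13,-2)=5.$$
For every other pair of points of $S_\varepsilon$, we have $\rho\ge5$. There are three cases.

(i) Two points of one block have $\rho=5$.

(ii) A point $x/y$ of a block has $x\ge1$ and $y\ge3$. Hence $\rho(x/y,-2)=x+2y\ge7$.

(iii) Any remaining two points have denominators $y,y'\ge3$ and are strictly separated by an integer. Hence $\rho\ge y+y'\ge6$.

The same holds for $S_{\varepsilon'}$. Thus $g$ preserves both sets $\{-\frac13,-\frac23\}$ and $\{-\frac23,-2\}$. It fixes three points, so it is the identity. Then $S_\varepsilon=S_{\varepsilon'}$, which forces $\varepsilon=\varepsilon'$. ∎

**5.5. Proof of the Theorem.** By Theorem 1.3, for every $\varepsilon\in\{0,1\}^m$ the cusp $X_m$ has a smoothing with Milnor fibre $M_\varepsilon\cong U(Y_\varepsilon)$.

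The three underlined vectors in 5.2 have pairwise determinants $3$, $4$ and $5$ up to sign, so they generate $N$. By Lemma 1.5, the fibre $M_\varepsilon$ is simply connected and has $b_2=Q-1=2m+2$. This proves (a).

If $m\ge2$, then $Q\ge7$. If $m=1$, then $Q=5$ and $G$ is cyclic by Lemma 5.3. In both cases, Proposition 2.2 gives (b).

Finally, a diffeomorphism $M_\varepsilon\to M_{\varepsilon'}$ makes $\Gamma(s_\varepsilon)$ and $\Gamma(s_{\varepsilon'})$ conjugate, by Proposition 3.4. Proposition 5.4 then gives $\varepsilon=\varepsilon'$. This proves (c). ∎
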